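# Component groups of Néron models via jumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety over a complete discretely valued field with algebraically closed residue field of characteristic $p\ge0$. We express the order of the component group of its Néron model in terms of Edixhoven's jumps of $A$ and of its dual. The formula holds for every reduction type and includes the $p$-part. For semistable $A$ it is Grothendieck's formula. For purely additive reduction it shows that the jumps alone determine the number of components. The proof uses Néron models over root stacks of $p$-power order, together with local duality.

## 1. Introduction

### 1.1. Setup and motivation

Let $K$ be a complete discretely valued field with ring of integers $R$, uniformiser $\pi$, normalised valuation $v$, and algebraically closed residue field $k$ of characteristic $p\ge0$. Let $A$ be an abelian $K$-variety of dimension $g$, with Néron model $\mathcal A$ and component group $\Phi=\pi_0(\mathcal A_s)$. We write $A'$ for the dual abelian variety. A prime always marks an object attached to $A'$.

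For $d$ prime to $p$, let $\mathcal A_d$ be the Néron model of $A$ over $R_d=R[\pi^{1/d}]$. As $d\to\infty$, the valuations of the elementary divisors of $\operatorname{Lie}\mathcal A\otimes R_d\to\operatorname{Lie}\mathcal A_d$ converge to real numbers $j_1,\dots,j_g$. These are the *jumps* of $A$ [Edi92]. Kaya, Maex and Waeterschoot compute them for Jacobians by a valuation on canonical forms, and ask how this picture extends to all abelian varieties [KMW].

We study what the jumps of an arbitrary abelian variety say about its reduction. Grothendieck described the prime-to-$p$ part of $\Phi$ by $\ell$-adic monodromy, and all of $\Phi$ in the semistable case [SGA7, IX.11]. Under wild ramification the $p$-part is harder to reach. Its exponent can be bounded [LL], and for a Jacobian it can be computed from a regular model of the curve [Lor90]. We show that the jumps give its order in general.

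### 1.2. Two correction terms

Let $B$ be the maximal abelian quotient of $\mathcal A_s^0$. The Poincaré biextension extends to $\mathcal A^0\times\mathcal A'^0$, and its special fibre comes from a unique biextension of $B\times B'$ [SGA7, VIII.4 and VIII.7]. This gives a homomorphism
$$\lambda\colon B\to B'^\vee,$$
with dual $\lambda'$. On $\ell$-adic Tate modules it is induced by the Weil pairing of $A$. It is an isogeny (see Section 3).

Let $A=E/\Lambda$ and $A'=E'/\Lambda'$ be the Raynaud uniformisations, and let $I$ be the absolute Galois group of $K$. Let $\bar\Lambda$ be the group of $I$-coinvariants of $\Lambda$ modulo torsion, viewed as a lattice in $\Lambda^I\otimes\mathbb Q$. Its rank is the toric rank of $\mathcal A_s$. We write $\operatorname{disc}(A)\in\mathbb Q_{>0}$ for the absolute value of the determinant of the monodromy pairing on $\bar\Lambda\times\bar\Lambda'$, computed with the valuation $v$.

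### 1.3. Main result

For a real number $j$, put
$$\kappa(j)=\begin{cases}\ell^{1/\varphi(\ell^n)}&\text{if $j$ is rational and its denominator is a prime power $\ell^n>1$,}\\ 1&\text{otherwise.}\end{cases}$$
Here $\varphi$ is Euler's function, and $\ell=p$ is allowed. For $j\in\mathbb Q\setminus\mathbb Z$, the number $\kappa(j)$ is the geometric mean of the absolute values of the conjugates of $1-\exp(2\pi i j)$.

**Theorem 1.1.** *For every abelian $K$-variety $A$,*
$$|\Phi|=\frac{\operatorname{disc}(A)}{\deg\lambda}\prod_{i=1}^g\kappa(j_i)\,\kappa(j_i').$$
*In particular, if $A$ has purely additive reduction, then $|\Phi|=\prod_i\kappa(j_i)\kappa(j_i')$.*

We neither use nor prove that the jumps are rational. All terms are unchanged by completion, so the theorem also applies over Henselian fields.

**Corollary 1.2.** *If $\mathcal A_s$ has toric rank zero and unipotent rank $r$, then*
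$$\sum_\ell(\ell-1)\,v_\ell(|\Phi|\deg\lambda)\le2r,$$
*where $\ell$ runs over all primes. In particular $|\Phi|\le4^r$.*

**Corollary 1.3.** *If $d$ is prime to $p$ and to the denominators of the rational jumps of $A$ and $A'$, then $\mathcal A_d$ has $d^{t}|\Phi|$ components, where $t$ is the toric rank of $\mathcal A_s$.*

**Remark 1.4.** For semistable $A$ the jumps vanish and $\lambda$ is an isomorphism, so Theorem 1.1 is Grothendieck's formula. For purely additive reduction it extends Nicaise's trace formula [Nic], which gives the prime-to-$p$ part. For purely additive Jacobians of curves of index one, it follows by combining [Lor90] with [EHN].

Bounds as in Corollary 1.2 were proved away from $p$ in [LO, Lor93], and for Jacobians in [Lor90]. The growth of component groups in tame towers is studied in [HN] for tamely ramified varieties, Jacobians and potentially multiplicative reduction. Overkamp and Vanni [OV] prove rationality of the jumps and of the motivic zeta function for unirational groups and for potentially totally multiplicative reduction.

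**Question 1.5.** Does Theorem 1.1 remain true if $\kappa(j)$ is replaced by $|1-\exp(2\pi ij)|$ for every nonzero jump?

### 1.4. The wild part

Suppose $p>0$. For an integer $u$ prime to $p$, put
$$n_u(A)=\#\{i:\ j_i\equiv u/p^n \pmod{\mathbb Z}\text{ for some }n\ge1\}.$$
We reduce Theorem 1.1 to the following statement, which is sharper because it holds for each $u$ separately.

**Proposition 1.6.** *Assume that $\mathcal A_s$ has toric rank zero and that neither $\ker\lambda$ nor $\ker\lambda'$ contains $\mu_p$. Then, for every $u$ prime to $p$,*
$$v_p(|\Phi|\deg\lambda)=n_u(A)+n_{-u}(A').$$

### 1.5. A brief outline of the proof

We extend Edixhoven's construction to roots of $\pi$ of order $q=p^n$, using the group scheme $\mu_q$ in place of a Galois group. The resulting special fibre $G$ has fixed locus $S\cong B\times\Phi$. Equivariant formal curves in $G/S$ form a module of length $n_u(A)$. We show that they extend to the affine line, where they define $S$-torsors.

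The main step identifies these torsors with the ones orthogonal to the equivariant curves of $G'$. We lift an orthogonal torsor to a disc of radius slightly greater than one. On the boundary of that disc it can be tested by duality over a large tame extension of $K$. Counting lengths then gives Proposition 1.6.

**Example 1.7.** The Kodaira types $\mathrm{II},\mathrm{III},\mathrm{IV},\mathrm I_n^*,\mathrm{IV}^*,\mathrm{III}^*,\mathrm{II}^*$ have jumps $\frac16,\frac14,\frac13,\frac12,\frac23,\frac34,\frac56$. The values of $\kappa(j)^2$ are $1,2,3,4,3,2,1$, as expected.

The Jacobian of $y^2=8x^6+x^3+2$ over $\mathbb Q_2^{\mathrm{ur}}$ has jumps $\frac16$ and $\frac12$ [KMW], so it has four components.

The Weil restriction of an elliptic curve with good reduction along a separable extension of degree $n$ has jumps $i/n$ for $0\le i<n$. Here $\Phi=0$, and the product in Theorem 1.1 is cancelled by $\deg\lambda=n^2$.

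### 1.6. Overview of the paper

Section 2 constructs Néron models over root stacks and recalls the duality theorems. Section 3 deduces Theorem 1.1 and its corollaries from Proposition 1.6, which is proved in Section 4.

## 2. Preliminaries

### 2.1. Notation and assumptions

For every $N\ge1$, let $R_N=R[\pi^{1/N}]$, with fraction field $K_N$. We view an action of $\mu_N$ on a ring as a grading by $\frac1N\mathbb Z/\mathbb Z$, and give $\pi^\alpha$ degree $\alpha$. The root stack $\mathfrak S_N=[\operatorname{Spec}R_N/\mu_N]$ is regular, with generic fibre $\operatorname{Spec}K$.

We use the following consequences of the linear reductivity of $\mu_N$.

- Fixed loci in smooth schemes are smooth.
- Equivariant maps to smooth schemes lift along nilpotent thickenings of affine schemes.
- An equivariant torsor under a smooth group defined on the coarse quotient descends to that quotient if the stabilisers act trivially on its fibres.

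If $p>0$, put $W=W(k)$. For a perfect $k$-algebra $\Sigma$, put $R(\Sigma)=W(\Sigma)\widehat\otimes_WR$ and $K(\Sigma)=R(\Sigma)[1/\pi]$. Brackets denote Teichmüller lifts. Cohomology is flat cohomology.

**Lemma 2.1.** *Let $\mathcal R$ be the henselisation of $R_N[y]$ along $\pi$, with $y$ homogeneous.*

(a) *Every element of $\mathcal R$ converges on a disc of radius greater than one.*

(b) *Let $\mathcal X$ be a smooth separated equivariant algebraic space of finite type over $\mathcal R$. Every equivariant section of $\mathcal X$ over $k[y]$ lifts equivariantly to $\mathcal R$.*

*Proof.* Part (a) holds because the weak completion of $R_N[y]$ is Henselian along $\pi$. For (b), lift formally, algebraise the formal section by [Bha, Theorem 1.1], and apply Artin–Popescu approximation [SP, Tag 0AH5] over the degree zero part of $\mathcal R$. ∎

### 2.2. Néron models over root stacks

**Proposition 2.2.** *There is a smooth separated group $\mathcal A_N$ of finite type over $\mathfrak S_N$, with generic fibre $A$, such that $\mathcal A_N(Z)=A(Z_K)$ for every regular morphism $Z\to\mathfrak S_N$ with $Z$ Noetherian. An $\mathcal A_N$-torsor over such a $Z$ is trivial if it is trivial over $Z_K$.*

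*Proof.* The scheme $\operatorname{Spec}R[z,a^{\pm1}]/(az^N-\pi)$ is a smooth cover of $\mathfrak S_N$. Let $O$ be its local ring at the generic point of $z=0$. Then $\operatorname{Spec}O\to\mathfrak S_N$ is faithfully flat and is a localisation of a smooth morphism.

The Néron mapping property gives a descent datum on the Néron model of $A$ over $O$. The model and the datum spread out to a smooth cover of $\mathfrak S_N$, so they descend. By Popescu's theorem, the mapping property over $O$ holds for regular morphisms, and it descends by uniqueness. Finally, a generic section of a torsor extends locally and uniquely, hence globally. ∎

We also regard $\mathcal A_N$ as a $\mu_N$-equivariant group scheme over $R_N$, and write $G_N$ for its special fibre. For $N$ prime to $p$ it is the usual Néron model with its Galois action. If $N\mid N_1$, there is a map $\mathcal A_N\otimes R_{N_1}\to\mathcal A_{N_1}$, and
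$$\mathcal A_N=(\operatorname{Res}_{R_{N_1}/R_N}\mathcal A_{N_1})^{\mu_{N_1/N}}.\tag{2.1}$$
Indeed, as in [Edi92], the right side is smooth and has the mapping property. Filtering $R_N/\pi$ by powers of its maximal ideal, we see that
$$\mathcal A_s\to G_N^{\mu_N}\ \text{ is surjective, with smooth connected unipotent kernel.}\tag{2.2}$$

### 2.3. Jumps

The flag of lattices in the next proof plays the role of the filtration defined by the canonical valuation in [KMW]. The lemma includes, for abelian varieties, the one-sided continuity left open in [OV, Remark 2.2].

**Lemma 2.3.** *We have $0\le j_i<1$. There is a basis $(e_i)$ of $\operatorname{Lie}\mathcal A$ such that, for every $N$, the vectors $\pi^{-\lfloor Nj_i\rfloor/N}e_i$ form a basis of $\operatorname{Lie}\mathcal A_N$.*

*Proof.* For $\alpha\in\mathbb Q$, put
$$L_\alpha=\{e\in\operatorname{Lie}A:\ \pi^\alpha e\in\operatorname{Lie}\mathcal A_N\}.$$
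By (2.1) this is independent of $N$, provided $N\alpha\in\mathbb Z$. These lattices increase with $\alpha$, satisfy $L_{\alpha+1}=\pi^{-1}L_\alpha$, and determine the graded modules $\operatorname{Lie}\mathcal A_N$.

Choose a basis $(e_i)$ of $L_0$ adapted to the flag $(L_\alpha/\pi L_0)_{-1\le\alpha\le0}$. Taking $N$ prime to $p$ shows that the numbers $\sup\{\beta:e_i\in L_{-\beta}\}$ are the jumps. It remains to prove that $L_\alpha=\bigcap_{\delta>0}L_{\alpha+\delta}$.

Let $e$ lie in the intersection. Choose a finite extension $F/K$ over which $A$ has a semiabelian model $\mathcal B$, and choose formal coordinates on $\mathcal B$. For rational $\delta>0$ there is an equivariant formal curve in some $\mathcal A_N$ with tangent vector $\pi^{\alpha+\delta}e$. It gives a formal curve $c_\delta(x)$ in $A$, defined over $K$, with tangent vector $e$.

Semiabelian models commute with base change. Hence the coordinates $\sum b_nx^n$ of $c_\delta$ satisfy $v(b_n)\ge-n(\alpha+\delta)$. Since $F$ is discretely valued, for any $n_0$ and all small $\delta$ we get $v(b_n)\ge-n\alpha$ for $n\le n_0$.

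Fix $N$ with $N\alpha\in\mathbb Z$, and let $\widehat O$ be the completion of the ring $O$ above. Let $O_1$ be its normalisation in a compositum with $F$. Let $\mathcal Z$ be the closure of $A$ in $\operatorname{Res}_{O_1/\widehat O}\mathcal B_{O_1}$. The curves $c_\delta(z^{N\alpha}y)$ give jets of every order in $\mathcal Z$, through the origin and with tangent vector $z^{N\alpha}e$.

By strong approximation for $\widehat O[[y]]$ [PP], there is a point of $\mathcal Z(\widehat O[[y]])$ with the same origin and tangent vector. Its generic fibre extends to $\mathcal A_N$ by Proposition 2.2. Thus $e\in L_\alpha$. ∎

In particular, for $d$ prime to $p$, the jumps of $A_{K_d}$ are the fractional parts of the $dj_i$.

**Lemma 2.4.** *Let $c\colon\operatorname{Spec}k[y]\to G_N$ be equivariant, with $y$ homogeneous and $c(0)=0$. Then $c$ becomes zero in $G_{N_1}$ for every sufficiently large multiple $N_1$ of $N$.*

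*Proof.* Let $\gamma\in\frac1N\mathbb Z$ represent the degree of $y$, and put $x=\pi^{-\gamma}y$. Lift $c$ by Lemma 2.1. The generic fibre of the lift descends to $K$ and extends to a disc $v(x)\ge-\gamma-\delta$ with $\delta>0$.

For $N_1\ge1/\delta$, put $y_1=\pi^{1/N_1}y$. Proposition 2.2 gives a map $\operatorname{Spec}R_{N_1}\langle y_1\rangle\to\mathcal A_{N_1}$. The image of the original lift in $\mathcal A_{N_1}$ is obtained by substituting $y_1=\pi^{1/N_1}y$, so its reduction is constant. ∎

Let $S$ be the quotient of $\mathcal A_s$ by its unipotent radical.

**Corollary 2.5.** *The number of zero jumps is $\dim S$. If $Nj_i\ge1$ for every nonzero jump, then $G_N^{\mu_N}=S$.*

*Proof.* The unipotent radical is an affine space, so it is covered by lines through the origin. By (2.2) and Lemma 2.4, it equals the kernel of $\mathcal A_s\to G_N$ for sufficiently divisible $N$. For every $N$, Lemma 2.3 gives $\dim G_N^{\mu_N}=\#\{i:Nj_i<1\}$. Both statements follow. ∎

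### 2.4. Duality

The Poincaré biextension extends uniquely to a biextension $\mathcal P$ of $\mathcal A_N\times\mathcal A_N'^0$ over $\mathfrak S_N$. To see this, extend the underlying line bundle to this regular stack. Then twist it by vertical divisors so that its rigidification along $\mathcal A_N\times0$ extends. The biextension laws extend too, because each component of the relevant special fibre meets the locus where the $\mathcal A_N'^0$-coordinates vanish.

Assume $p>0$. We use the following theorems of Bégueri, Bester, Bertapelle and Suzuki, in the form given in [Suz, Theorems A–C and §5]. Pro-algebraic groups are perfect, as in [Ser].

**Theorem 2.6.**

(a) *Grothendieck's pairing $\Phi\times\Phi'\to\mathbb Q/\mathbb Z$ is perfect. Hence $|\Phi|=|\Phi'|$, and $\mathcal A'^0$ is the only open subgroup $\mathcal H\subset\mathcal A'$ for which the Poincaré biextension extends to $\mathcal A\times\mathcal H$.*

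(b) *Regard $\mathcal A'^0(R)$ as a connected pro-algebraic group. Cup product gives an isomorphism*
$$H^1(K,A)\cong\operatorname{Ext}^1(\mathcal A'^0(R),\mathbb Q/\mathbb Z).$$
*At a point $P$ over a perfect field $k_1$, the fibre of the extension attached to $\eta$ is the residue of $\eta\cup P\in\operatorname{Br}K(k_1)$.*

(c) *For a finite unipotent commutative $k$-group $H$ with Cartier dual $H^D$, cup product similarly gives*
$$H^2_{w=0}(k[[w]],H)\cong\operatorname{Ext}^1\big(H^1(k[[w]],H^D),\mathbb Q/\mathbb Z\big).$$

An extension of a connected pro-algebraic group by $\mathbb Q/\mathbb Z$ is trivial exactly when its fibres over all perfect fields are trivial.

## 3. Proof of Theorem 1.1

We first reduce to the hypotheses of Proposition 1.6.

**Lemma 3.1.** *There is an abelian variety $A_1$ of toric rank zero, with the same $\lambda$ as $A$, such that $A_1$ and $A_1'$ have the same nonzero jumps as $A$ and $A'$ respectively, and $|\Phi|=\operatorname{disc}(A)\,|\Phi_{A_1}|$.*

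*Proof.* The group $E$ is an extension of an abelian variety $D$ with potentially good reduction by a torus with character group $\Lambda'$. The maximal split subtorus $T$ has character group $\bar\Lambda'$. Put $E_1=E/T$ and $\Lambda_1=\ker(\Lambda\to\bar\Lambda)$.

Restricting the uniformisation data to $\Lambda_1\times\Lambda_1'$ gives dual 1-motives $[\Lambda_1\to E_1]$ and $[\Lambda_1'\to E_1']$. A polarisation of $A$ restricts to them, and its form on $\Lambda_1$ is positive definite. Thus $A_1=E_1/\Lambda_1$ is an abelian variety with dual $E_1'/\Lambda_1'$ [BL]. It has toric rank zero because $\Lambda_1^I=0$.

Over each tame extension, the Néron models of $A$ and $E$ have the same formal identity component [BX, Theorem 2.3], and likewise for $A_1$ and $E_1$. As $T$ is split, the Néron lft-models of $T$, $E$, $E_1$ form a short exact sequence [BLR, proof of 10.1/7]. This proves the assertion about jumps and identifies the abelian parts. The two maps $\lambda$ agree, since on Tate modules both are given by the Weil pairing of $D$.

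Put $\mathcal K=\ker(H^1(K,\Lambda)\to H^1(K,E))$, and define $\mathcal K_1$ similarly. The cohomology sequences of the uniformisations give
$$|\Phi|=|\Phi_E/\Lambda^I|\cdot|\mathcal K|,\qquad|\Phi_{A_1}|=|\Phi_{E_1}|\cdot|\mathcal K_1|.$$
The map $H^1(K,E)\to H^1(K,E_1)$ is injective, and $H^1(K,\Lambda_1)\to H^1(K,\Lambda)$ is surjective with kernel $\bar\Lambda/\Lambda^I$. Hence $|\mathcal K_1|=[\bar\Lambda:\Lambda^I]\,|\mathcal K|$.

The exact sequence $0\to X_*(T)\to\Phi_E\to\Phi_{E_1}\to0$ gives
$$|\Phi_E/\Lambda^I|=|\Phi_{E_1}|\,[X_*(T):\Lambda^I].$$
The last factor is a generalised index in $\operatorname{Hom}(\bar\Lambda',\mathbb Q)$, where $\Lambda^I$ is embedded by the monodromy pairing. Therefore $|\Phi|/|\Phi_{A_1}|=[X_*(T):\bar\Lambda]=\operatorname{disc}(A)$. ∎

**Lemma 3.2.** *If the toric rank is zero, then $\lambda$ is an isogeny, and both sides of Theorem 1.1 have the same $\ell$-adic valuation for every $\ell\ne p$.*

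*Proof.* Let $T$ be the part of $T_\ell A$ fixed by wild inertia, and let $\sigma$ generate tame inertia. The eigenvalue $1$ of $\sigma$ has multiplicity $2\dim S$ [LO, Theorem 1.3]. Here this is the rank of $T^\sigma=T_\ell B$. So $T^\sigma\to T_\sigma/\mathrm{tors}$ is injective with finite cokernel. The Weil pairing identifies this map with $T_\ell\lambda$, so $\lambda$ is an isogeny.

The $\ell$-part of $\Phi$ is the torsion of $T_\sigma$ [SGA7, IX.11.3.8]. Computing the cokernel of $1-\sigma$ on $T/T^\sigma$ gives
$$v_\ell(|\Phi|\deg\lambda)=\sum_{\zeta\ne1}v_\ell(1-\zeta),$$
where $\zeta$ runs over the eigenvalues of $\sigma$.

Now apply [LO, Theorem 1.3] and Corollary 2.5 over $K_n$, for $n$ prime to $p$. They show that the number of eigenvalues with $\zeta^n=1$ is the total number of jumps of $A$ and $A'$ in $\frac1n\mathbb Z$. Finally, $v_\ell(1-\zeta)$ equals $1/\varphi(\ell^m)$ if $\zeta$ has order $\ell^m>1$, and is zero for all other roots of unity $\zeta\neq 1$. ∎

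**Lemma 3.3.** *Suppose the toric rank is zero and $\mu_p\subset\ker\lambda$. Then there is an isogenous variety $A_1$ such that $A_1$ and $A_1'$ have the same jumps as $A$ and $A'$ respectively, $\deg\lambda_1=\deg\lambda/p$, and $|\Phi_{A_1}|=p\,|\Phi|$.*

*Proof.* Being of multiplicative type, $\mu_p$ lifts from $B$ to $\mathcal A_s^0$ and then to $\mathcal A^0$. By (2.2) it remains a closed subgroup of $\mathcal A_d$ for all $d$ prime to $p$. Put $A_1=A/\mu_p$.

A point of $A_1(K_d)$ whose class in $H^1(K_d,\mu_p)$ is represented by a unit lies in $(\mathcal A_d/\mu_p)(R_d)$. So this subgroup has finite index, and $\mathcal A_d/\mu_p$ is open in the Néron model of $A_1$ [BLR, 7.1/1]. The map $\mathcal A\otimes R_d\to\mathcal A_d$ is a base change of the corresponding map between the quotients by $\mu_p$. The cokernels on invariant differentials therefore agree, and $A_1$ has the same jumps as $A$.

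Restrict the biextension of $\mathcal A_d^0\times\mathcal A_d'$ to $\mu_p\times\mathcal A_d'$. This extends the $\mathbb Z/p$-cover $A_1'\to A'$ to a finite étale cover of $\mathcal A_d'$, which is then the Néron model of $A_1'$. So $A_1'$ has the same jumps as $A'$.

For $d=1$ the cover splits over $\mathcal A_s'^0$, because $\mu_p\subset\ker\lambda$. Thus $|\Phi_{A_1'}|=p|\Phi'|$ and $B_1'=B'$, while $B_1=B/\mu_p$. The remaining assertions follow from functoriality and Theorem 2.6(a). ∎

*Proof of Theorem 1.1.* The statement is symmetric in $A$ and $A'$. By Lemmas 3.1–3.3, it remains to compare $p$-adic valuations under the hypotheses of Proposition 1.6. Average that proposition over $u\in(\mathbb Z/q)^\times$, for a large power $q$ of $p$. A jump with denominator $p^n>1$ is counted for a proportion $1/\varphi(p^n)$ of the classes $u$, and no other jump is counted. This is the required equality. ∎

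*Proof of Corollaries 1.2 and 1.3.* By Corollary 2.5, $A$ and $A'$ have $2r$ nonzero jumps in total. Each contributes at most $1$ to the sum in Corollary 1.2, and $\kappa\le2$.

In Corollary 1.3, multiplication by $d$ preserves every $\kappa(j)$ and the number of zero jumps. Hence $\mathcal A_s^0$ surjects onto the semiabelian quotient of $G_d^0$, and $\mu_d$ acts trivially on that quotient. By (2.2), the semiabelian quotient is unchanged. So $\lambda$ and $\bar\Lambda$ are unchanged, while the monodromy pairing is multiplied by $d$. ∎

## 4. The wild part of the component group

We now prove Proposition 1.6 and keep its hypotheses. Since $\ker\lambda$ and $\ker\lambda'$ are Cartier dual, neither has a $k$-point of order $p$. We fix a splitting $S=B\times\Phi$. The numbers $n_{\pm u}$ depend only on $u$ modulo a power of $p$, so we may assume $u>0$.

The set $Z_u=\{u/p^n:n\ge0\}$ is closed in $\mathbb R/\mathbb Z$ and contains $0$. Choose a power $q$ of $p$ so large that each jump $j$ of $A$ satisfies one of the following:

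- $j\in Z_u$ and $qj\in\mathbb Z$;
- the interval $[\lfloor qj\rfloor/q,\,j]$ is disjoint from $Z_u$.

We require the same for $A'$ and $Z_{-u}$. Choose $\delta_0>0$ smaller than the distance of each such interval from the corresponding set $Z_{\pm u}$.

Put $\mu=\mu_q$ and $G=G_q$. By Corollary 2.5, $G^\mu=S$. Put $V=(G/S)^0$. The biextension $\mathcal P$ gives $\mu$-invariant homomorphisms
$$\rho\colon G\to B'^\vee,\qquad\rho'\colon G'^0\to B^\vee,$$
which extend $\lambda$ and $\lambda'$.

### 4.1. Equivariant curves

Let $H$ be a smooth commutative $k$-group with an action of $\mu$. A *curve of degree $\gamma$* in $H$ is an equivariant point $c\in H(k[[y]])$ with $c(0)=0$, where $\deg y=\gamma$. It is *polynomial* if it lies in $H(k[y])$. The group $k^\times$ acts on curves by scaling $y$.

On a $\mathbb Z_{(p)}[k^\times]$-module, let $\mathrm{av}_\ell$ denote averaging over the $\ell$-th roots of unity. An element is *typical* if it is killed by $\mathrm{av}_\ell$ for all primes $\ell\ne p$.

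By Cartier theory [Zin], $\prod_\ell(1-\mathrm{av}_\ell)$ projects curves onto typical curves and preserves tangent vectors. The typical curves of degree $\gamma$ form a $W$-module $M_\gamma(H)$, on which $k^\times$ acts by Teichmüller lifts. There are exact sequences
$$0\to M_{p\gamma}(H)\xrightarrow{\,y\mapsto y^p\,}M_\gamma(H)\to\operatorname{Lie}_\gamma H\to0,\tag{4.1}$$
where the first map is semilinear and $\operatorname{Lie}_\gamma H$ is dual to the degree $\gamma$ part of the cotangent space. Surjectivity follows by choosing homogeneous formal coordinates. The module $M_0(H)$ is the ordinary Cartier module of $H^\mu$.

Put
$$M=M_{u/q}(V),\qquad M'=M_{-u/q}(G').$$
By Lemma 2.3, the cotangent space of $G$ has degrees $\lfloor qj_i\rfloor/q$. So (4.1) and the choice of $q$ give
$$\operatorname{length}M=n_u(A),\qquad\operatorname{length}\big(M'/M_0(B')\big)=n_{-u}(A').\tag{4.2}$$

The next two lemmas also apply to $A'$, with $-u$ in place of $u$.

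**Lemma 4.1.** *We have $(G/S)^\mu=0$. Every typical curve in $V$ is polynomial, and every polynomial curve in $V$ is killed by almost all $\mathrm{av}_\ell$.*

*Proof.* Let $x\in G(k)$ have fixed image in $G/S$. Then $\zeta\mapsto\zeta x-x$ is a homomorphism from $\mu$ to $B\cap\ker\rho=\ker\lambda$. It vanishes by hypothesis, so $x\in S$. Fixed loci are smooth, so $(G/S)^\mu=0$.

The connected group $\mu$ acts trivially on each stable étale subgroup of $V$. Hence all such subgroups vanish. In particular $V[\ell]=0$ for $\ell\ne p$, and $V$ is unipotent.

Let $V_1$ be the last nonzero subgroup of the form $p^iV$. It is a vector group, and its homogeneous additive functions span its cotangent space. They give an equivariant étale isogeny $V_1\to\operatorname{Lie}V_1$, which is an isomorphism by the previous paragraph. By linear reductivity, $V\to V/V_1$ has an equivariant section as a map of schemes. So $V/V_1$ has no nonzero fixed points. By induction, $V\cong\operatorname{Lie}V$ as a pointed $\mu$-scheme. Thus every homogeneous tangent vector belongs to a polynomial curve.

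Embed $V$ in a group of unitriangular matrices. The scalings of a given polynomial curve then generate a group of curves with bounded polynomial degree. Its image under $\mathrm{av}_\ell$ is a polynomial in $y^\ell$, so it vanishes for large $\ell$. The typical projector therefore preserves polynomial curves. Since $M_0(V)=0$, induction with (4.1) finishes the proof. ∎

**Lemma 4.2.** *If $c\in M$ lifts to a polynomial curve in $G$, then $c=0$.*

*Proof.* For a large power $q_1$ of $p$, the curve $c$ vanishes in $G_{q_1}/S$ by Lemma 2.4. By Lemma 2.3, the map $V\to G_{q_1}/S$ is injective on $\operatorname{Lie}_\gamma$ for every $\gamma\in Z_u$. By (4.1) it is injective on $M$. ∎

### 4.2. Torsors on the affine line

Let $X$ be the typical part of the $p$-primary torsion group $H^1(k[s],S)$, and put $w=1/s$. For a perfect field $k_1/k$, let $\mathbf Y(k_1)$ be the group of extensions of $S$ by $\mathbb G_m$ over $k_1[[w]]$ that are trivial modulo $w$. Writing $\Phi^*=\operatorname{Hom}(\Phi,\mathbb Q/\mathbb Z)$, we have
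$$\mathbf Y(k_1)=\widehat{B^\vee}(wk_1[[w]])\oplus\big(\Phi^*\otimes(1+wk_1[[w]])\big).$$
The typical part of $\mathbf Y(k)$ is $Y=M_0(B^\vee)\oplus(\Phi^*\otimes W)$.

**Lemma 4.3.** *Cup product identifies $X$ with $\operatorname{Hom}_W(Y,W[1/p]/W)$. A class $\xi$ annihilates a submodule $Y_1$ exactly when $\xi\cup\mathcal E=0$ in $\operatorname{Br}k_1((w))$ for all $k_1$ and all $\mathcal E\in\mathbf Y(k_1)$ whose typical part lies in $Y_1\otimes_W W(k_1)$.*

*Proof.* For finite unipotent $H$, dévissage to $\mathbb Z/p$ and $\alpha_p$ gives $H^1(\mathbb P^1,H)=H^2(\mathbb P^1,H)=0$. Hence $H^1(k[s],H)=H^2_{w=0}(k[[w]],H)$. For a multiplicative $p$-group $H$, both $H^1(k[s],H)$ and $H^1(k[[w]],H^D)$ vanish.

Apply Theorem 2.6(c) to the unipotent part of $S[p^n]$ and let $n$ grow. By the Kummer sequences for $B$ and $B^\vee$, this gives
$$H^1(k[s],S)\cong\operatorname{Ext}^1(\mathbf Y,\mathbb Q/\mathbb Z).$$

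By Cartier theory, $\mathbf Y$ is a product of copies of $k_1\mapsto Y\otimes_WW(k_1)$, indexed by the positive integers $n$ prime to $p$. An element $a\in k^\times$ acts on the $n$-th copy by $[a^n]$. The extension group of each copy is $\operatorname{Hom}_W(Y,W[1/p]/W)$ [Ser, §8]. The typical part is the summand $n=1$.

The last assertion follows because a $p$-primary Brauer class over $k_1((w))$ is determined by its residue. ∎

We define two maps
$$\partial\colon M\to X,\qquad f\colon M'\to Y.$$
For $\partial$, pull back the $S$-torsor $G\to G/S$ along a polynomial curve. The group $\mu$ acts trivially on the fibre at the origin, so the torsor descends to $k[s]$, where $s=y^q$.

For $f$, restrict $\mathcal P$ to $S\times c$. The resulting extension of $S$ is equivariantly trivial at the origin, so it descends to $k[[w]]$, where now $w=y^q$.

Both constructions make sense without typicality. They are additive and take scaling by $a$ to scaling by $a^q$. Hence they commute with the typical projectors and are semilinear for an automorphism of $W$.

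**Lemma 4.4.** *The maps $\partial$ and $f$ are injective, and $\partial M\subset f(M')^\perp$.*

*Proof.* If $\partial c=0$, then $c$ lifts to a polynomial curve in $G$. So $c=0$ by Lemma 4.2.

For orthogonality, work over $k_1((w))$. The parameter of a curve $c\in M$ is inverse to that of a curve $c'$ of degree $-u/q$ in $G'$, so both use the same $\mu$-torsor. The extension $f(c')$ extends from $S$ to the corresponding twist of $G$. The torsor $\partial c$ becomes trivial in that twist. Hence their cup product vanishes.

Now let $c\in M'$ satisfy $f(c)=0$. Then $c$ lies in $\ker\rho'$. Since $\lambda'$ is an isogeny, $\ker\rho'\to V'$ is a torsor under the finite group $H=S'\cap\ker\rho'$. The image of $c$ in $V'$ is polynomial by Lemma 4.1. Pulling back along it gives an equivariant $H$-torsor $\mathcal T\to\mathbb A^1$ with formal section $c$.

Let $\mathcal C\subset\mathcal T$ be the schematic closure of this section. It is integral and $\mu$-stable. Its function field lies in $k((y))$, so it is separable over $k(y)$. Thus $\mathcal C$ maps finitely and birationally onto a component of the étale cover $\mathcal T/H^0$, and by normality this map is an isomorphism.

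The fibre of $\mathcal C$ over the origin is its Galois group $\Psi\subset H(k)$. This is a $p$-group, since the cover of $\mathbb A^1$ is abelian. It injects into $\Phi'$, because $\ker\lambda'$ has no points of order $p$.

Let $Q\in\Phi\subset S$ have order $p^n$, and let $\mathcal L$ be the restriction of $\mathcal P$ to $Q\times\mathcal C$. The bundle $\mathcal L^{p^n}$ is canonically trivial. Since $f(c)=0$, there is an invariant section $\theta$ of $\mathcal L$ over $k[[y]]$ with $\theta^{p^n}=1$.

The extension $k((y))/k(\mathcal C)$ is separable, so $\theta$ is a rational section. It has no zeros or poles, and it is invariant. Therefore $\mu$ acts trivially on the fibres of $\mathcal P$ over $Q\times\Psi$.

The character by which $\mu$ acts on the fibres over $S\times(B'+\Psi)$ is biadditive, locally constant and killed by $q$. So it is trivial everywhere. Let $\mathcal H\subset\mathcal A'$ be the open subgroup with component group $\Psi$. The pullback of $\mathcal P$ to $\mathcal A\times\mathcal H$ then descends from $\mathfrak S_q$ to $R$. By Theorem 2.6(a), $\Psi=0$.

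Thus $c$ is polynomial. By Lemma 4.2 it lies in $S'$, which contains no rational curve. Hence $c=0$. ∎

### 4.3. Torsors on a disc

The following lemma does not depend on the hypotheses of this section. We will apply it over $K_d$.

**Lemma 4.5.** *Let $\eta\in H^1(K\langle x\rangle,A)$ be a torsion class with $\eta(0)=0$. Suppose that $\eta([x])=0$ over $K(k_1)$, where $k_1$ is an algebraic closure of $k(x)$. Then $\eta$ vanishes over $R[[x^{1/q_1}]][1/\pi]$ for some power $q_1$ of $p$.*

*Proof.* The class comes from a torsor under $H=A[n]$, for some $n$. Embed $H$ in $T=\operatorname{Res}_{H^D/K}\mathbb G_m$, and put $C=T/H$. Tate algebras in one variable are principal ideal domains, so $H^1(K\langle x\rangle,T)=0$. Hence $\eta$ is the pullback of the $A$-torsor
$$(A\times T)/H\to C$$
along some $c\in C(K\langle x\rangle)$. This pullback is additive in $c$, so we may assume $c(0)=1$.

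Embed $C$ in $\mathrm{GL}_r$. The coefficients of the power series $c$ commute, so they can be simultaneously triangularised over a finite extension. The diagonal entries of $c$ are then units of a Tate algebra with constant term $1$, and are therefore integral. It follows that the coefficients generate a bounded $R$-algebra and preserve a lattice. So we may assume $c\in\mathrm{GL}_r(R\langle x\rangle)$. By smoothness, there is an $m$ such that the torsor has an analytic section on the subgroup of $C$ congruent to $1$ modulo $\pi^m$.

Let $\Sigma$ be the perfection of the henselisation of $k[x]$ at the origin. The ring $R(k_1)$ is the completed strict henselisation of $\bigcup_nR\langle x^{1/p^n}\rangle_{(\pi)}$. By the hypothesis and smoothness, $\eta$ vanishes on the generic fibre of an étale $R\langle x^{1/p^n}\rangle$-scheme with nonempty special fibre. Since $R(\Sigma)$ is strictly Henselian, we obtain
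$$\eta([b])=0\ \text{ over }K(\Sigma)\tag{4.3}$$
for every $b\in\Sigma$ whose residue avoids a fixed finite subset of $k$.

We next remove this restriction for $b=x$. The rule $b\mapsto c([b])\bmod\pi^m$ defines a map $\bar c$ from the perfect affine line to the perfect Greenberg transform of $\mathrm{GL}_r$. For large $h$, the closure of the image of
$$(b_1,\dots,b_h)\mapsto\bar c(b_1)\cdots\bar c(b_h)$$
is a subgroup containing the image of $\bar c$.

A dominant map of perfect varieties is generically an étale map followed by a projection with affine space fibres. So for general $(a_i)\in k^h$ there are $b_i\in\Sigma$, with residues $a_i$, such that
$$\prod_i\bar c(b_i)=\bar c(x)\prod_i\bar c(a_i).$$
By the choice of $m$ and by (4.3),
$$\eta([x])=\sum_i\eta([b_i])-\sum_i\eta([a_i])=0\quad\text{over }K(\Sigma).$$

Finally, $R(\Sigma)$ is the $\pi$-adic completion of the union of the henselisations of the rings $R\langle x^{1/p^n}\rangle$ at their closed origins. The torsor is smooth and projective, so it has a point over the generic fibre of this union [GR, Proposition 5.4.21]. That point is defined at a finite level, which maps to $R[[x^{1/p^n}]][1/\pi]$. ∎

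### 4.4. The orthogonal complement

**Proposition 4.6.** *We have $f(M')^\perp=\partial M$.*

*Proof.* Let $\xi\in f(M')^\perp$. Since the affine line has no higher cohomology with coefficients in $\mathbb G_a$, we may regard $\xi$ as a class in $H^1(k[s],\mathcal A_s)$. It comes from a finite subgroup of $S$, so it is split by a Frobenius cover followed by a finite étale cover.

Lift this cover to a finite flat algebra $\mathcal R_1$ over the henselisation $\mathcal R$ of $R[s]$. Applying Lemma 2.1 to $(\operatorname{Res}_{\mathcal R_1/\mathcal R}\mathcal A)/\mathcal A$, we lift $\xi$ to a class $\tilde\xi\in H^1(\mathcal R,\mathcal A)$. This class is torsion, and we replace it by its $p$-primary part. Its generic fibre extends to a $p$-primary class on a disc of radius greater than one.

Consider the integers
$$d=(p^m-1)/u,$$
where $m$ is large and $u\mid p^m-1$. Put $\varpi=\pi^{1/d}$. We may assume that $q\mid p^m$, that $1/d<\delta_0$, and that the disc contains $\{v(s)\ge-1/d\}$.

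Identify $\mu$ with the $p$-primary factor of $\mu_{dq}$ through the quotient map $\mu_{dq}\to\mu_q$. Since $du\equiv-1\pmod q$, the element $\varpi^{1/q}$ has degree $-u/q$. For a perfect field $k_1/k$, let
$$\mathbf F(k_1)\subset A'(K_d(k_1))$$
be the group of $\mu$-equivariant $R_{dq}(k_1)$-points of $\mathcal A_q'$ that reduce to the origin. It defines a connected pro-unipotent group.

**Step 1.** *For all large $m$, we have $\tilde\xi([a]/\varpi)\cup P=0$ for all $k_1$, all $a\in k_1^\times$ and all $P\in\mathbf F(k_1)$.*

Otherwise, choose counterexamples $(k_m,a_m,P_m)$ for infinitely many $m$. Let $\mathcal O$ be a nonprincipal ultraproduct of the rings $R_d(k_m)$, and let $k^*$, $a$, $P$ be the corresponding ultraproducts. Then
$$\mathcal O\Big/\bigcap_n\varpi^n\mathcal O=k^*[[w]],$$
where $\varpi$ maps to $w$ and $\pi$ maps to zero. Hence $\mathcal O[1/\varpi]$ is a Henselian valuation ring with residue field $k^*((w))$.

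Evaluate a fixed element of $\mathcal R$ at $s=[a_m]/\varpi$. By Lemma 2.1(a), the terms with nonunit coefficients have valuation at least $1/2$ once $m$ is large. So evaluation defines a map $\mathcal R\to\mathcal O[1/\varpi]$, which reduces to $s\mapsto a/w$.

The $P_m$ define an equivariant point of $\mathcal A_q'^0$ over $\mathcal O[\varpi^{1/q}]$. Its reduction is a curve $c$ of degree $-u/q$ in $G'$ over $k^*$. Through $\mathcal P$, this point gives an extension of $\mathcal A$ by $\mathbb G_m$ over $\mathcal O[1/\varpi]$.

The boundary of $\tilde\xi([a]/\varpi)$ for this extension reduces to $\xi(a/w)\cup f(c)$. After rescaling $w$, Lemma 4.3 shows that this class is zero. The ring is Henselian, so the boundary itself is zero. Thus $\tilde\xi([a]/\varpi)\cup P=0$ over the fraction field of $\mathcal O$.

All these cup products are values of one Azumaya algebra on the product of $A'$ with a smooth $K$-curve over which $\tilde\xi$ is defined. Being a matrix algebra is a first-order condition. So the cup product vanishes for almost all of the chosen $m$, a contradiction.

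Fix a large $m$. Let $\epsilon\in\mathbb Z_p[\mu_d]$ be the idempotent of the characters $\zeta\mapsto[\zeta]^{p^b}$, $b\ge0$. Let it act on $\tilde\xi$ by scaling $s$, and put $\eta=\epsilon\tilde\xi$. As $\mu_d$ acts on $X$ by Teichmüller lifts, $\eta$ is again a lift of $\xi$.

**Step 2.** *For $k_1$ algebraically closed and $a\in k_1^\times$, we have $\eta([a]/\varpi)=0$ in $H^1(K_d(k_1),A)$.*

Let $\mathbf U$ be the kernel of the map from $\mathcal A_d'^0(R_d)$ to the semiabelian quotient of $G_d'^0$. By the semistable reduction theorem, $\mu_d$ acts on the Tate module of this quotient through a group of bounded order. So for large $d$ some $\zeta_0\ne1$ acts trivially on the quotient. The characters selected by $\epsilon$ are faithful, so $1-\zeta_0$ is invertible on $\epsilon\mathbb Z_p[\mu_d]$.

We claim that $\epsilon\mathbf F=\epsilon\mathbf U$, where $\mu_d$ acts as the Galois group of $K_d/K$. Consider the map of smooth $R$-groups
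$$\big(\operatorname{Res}_{R_{dq}/R}(\mathcal A_q'\otimes R_{dq})\big)^\mu\to\operatorname{Res}_{R_d/R}\mathcal A_d'.$$
Their Lie algebras are spanned by the vectors $\pi^\beta e_i'$ with $\beta\in\frac1d\mathbb Z$, subject to $-\beta\le\lfloor qj_i'\rfloor/q$ and $-\beta\le j_i'$ respectively.

The idempotent selects the exponents $\beta\equiv p^b/d\pmod{\mathbb Z}$ with $0\le b<m$. Each lies within $1/d$ of $u/p^{m-b}$. By the choice of $\delta_0$, the two conditions are equivalent for these exponents. So the map is an isomorphism on the $\epsilon$-parts of the Lie algebras.

It is therefore an isomorphism on the $\epsilon$-parts of the congruence subgroups modulo $\pi$. On the $\epsilon$-parts of the images of $\mathbf F$ and $\mathbf U$ in the special fibres, it is an étale map of smooth connected groups. Hence $\epsilon\mathbf F\to\epsilon\mathbf U$ is surjective. It is also injective, which proves the claim.

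Let $\mathcal E$ be the extension attached to $\tilde\xi([a]/\varpi)$ by Theorem 2.6(b). By Step 1 it is trivial on $\mathbf F$. The Galois action scales $[a]/\varpi$ by $\zeta^{-1}$, so the extension attached to $\eta([a]/\varpi)$ is the pullback $\epsilon^*\mathcal E$.

By the claim, $\epsilon^*\mathcal E$ is trivial on $\mathbf U$. It therefore comes from the semiabelian quotient, and is fixed by $\zeta_0$. Since $1-\zeta_0$ is invertible on the $\epsilon$-part, it is zero. Theorem 2.6(b) now proves Step 2.

**Step 3.** *The class $\xi$ is the boundary of a typical curve at a higher level.*

Apply Lemma 4.5 over $K_d$, with $x=\varpi s$. Its hypotheses hold by Step 2 and because $H^1(R,\mathcal A)=0$. We find a power $q_1\ge q$ of $p$ such that $\eta$ vanishes over $R_d[[x^{1/q_1}]][1/\pi]$.

Choose an integer $u_1$ with $du_1\equiv-1\pmod{q_1}$, and put
$$Z=[\operatorname{Spec}R_{q_1}\langle y\rangle/\mu_{q_1}],\qquad\deg y=u_1/q_1,\qquad s=y^{q_1}.$$
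Then $Z_K$ is a disc over $K$ with coordinate $z=\pi^{-u_1/q_1}y$. Over $K_d$, the function $x$ has the root $x^{1/q_1}=\varpi^{(1+du_1)/q_1}z$ on this disc, and this root has valuation at least $1/(dq_1)>0$. Hence $\eta$ vanishes on $Z_K\otimes K_d$. As $d$ is prime to $p$, it vanishes on $Z_K$.

By Proposition 2.2, the induced $\mathcal A_{q_1}$-torsor on $Z$ is trivial. On the special fibre, this says that $\xi=\partial c$ for an equivariant map $c\colon\mathbb A^1\to G_{q_1}/S$. Put $V_1=(G_{q_1}/S)^0$ and apply Lemma 4.1 at level $q_1$. It shows that $c(0)=0$ and that we may replace $c$ by its typical part. Thus
$$\xi\in\partial M_{u_1/q_1}(V_1).$$

**Step 4.** *The higher level gives no new boundaries.*

Since $u_1\equiv u\pmod q$, the substitution $y\mapsto y^{q_1/q}$ gives $\partial M\subset\partial M_{u_1/q_1}(V_1)$. The first module has length $n_u(A)$.

We have $u_1\equiv u(1+p^m+p^{2m}+\cdots)\pmod{q_1}$. So for $p^n\le q_1$, the class of $u_1/p^n$ lies within $1/d$ of $Z_u$. By the choice of $\delta_0$, it can equal $\lfloor q_1j_i\rfloor/q_1$ only if $j_i\in Z_u$. By (4.1), the module $M_{u_1/q_1}(V_1)$ has length at most $n_u(A)$. The two modules of boundaries are therefore equal, and $\xi\in\partial M$. ∎

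*Proof of Proposition 1.6.* On $M_0(B')$, the first component of $f$ is the map $M_0(B')\to M_0(B^\vee)$ induced by $\lambda'$. It is injective. Its cokernel has length $v_p(\deg\lambda)$, because the $p$-part of $\ker\lambda'$ is connected. So $f(M_0(B'))$ has colength $v_p(|\Phi|\deg\lambda)$ in $Y$. Since $f$ is injective, (4.2) gives
$$\operatorname{length}\big(Y/f(M')\big)=v_p(|\Phi|\deg\lambda)-n_{-u}(A').$$
By Lemma 4.3, the left side is the length of $f(M')^\perp$. By Proposition 4.6, Lemma 4.4 and (4.2), this length is $n_u(A)$. ∎

## References

[Bha] B. Bhatt, *Algebraization and Tannaka duality*, Camb. J. Math. 4 (2016).

[BL] S. Bosch, W. Lütkebohmert, *Degenerating abelian varieties*, Topology 30 (1991).

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron models*, Springer, 1990.

[BX] S. Bosch, X. Xarles, *Component groups of Néron models via rigid uniformization*, Math. Ann. 306 (1996).

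[Edi92] B. Edixhoven, *Néron models and tame ramification*, Compositio Math. 81 (1992).

[EHN] D. Eriksson, L. H. Halle, J. Nicaise, *A logarithmic interpretation of Edixhoven's jumps for Jacobians*, Adv. Math. 279 (2015).

[GR] O. Gabber, L. Ramero, *Almost ring theory*, Lecture Notes in Math. 1800, 2003.

[HN] L. H. Halle, J. Nicaise, *Néron models and base change*, Lecture Notes in Math. 2156, 2016.

[KMW] E. Kaya, M. Maex, A. Waeterschoot, *Jumps of Jacobians via orthogonal canonical forms*, arXiv:2308.10241.

[LL] Q. Liu, D. Lorenzini, *Special fibers of Néron models and wild ramification*, J. reine angew. Math. 532 (2001).

[LO] H. W. Lenstra, F. Oort, *Abelian varieties having purely additive reduction*, J. Pure Appl. Algebra 36 (1985).

[Lor90] D. Lorenzini, *Groups of components of Néron models of Jacobians*, Compositio Math. 73 (1990).

[Lor93] D. Lorenzini, *On the group of components of a Néron model*, J. reine angew. Math. 445 (1993).

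[Nic] J. Nicaise, *Trace formula for component groups of Néron models*, arXiv:0901.1809.

[OV] O. Overkamp, I. Vanni, *Unirational algebraic groups and tame ramification*, arXiv:2604.18436.

[PP] G. Pfister, D. Popescu, *Die strenge Approximationseigenschaft lokaler Ringe*, Invent. Math. 30 (1975).

[Ser] J.-P. Serre, *Groupes proalgébriques*, Publ. Math. IHÉS 7 (1960).

[SGA7] A. Grothendieck et al., *Groupes de monodromie en géométrie algébrique I*, Lecture Notes in Math. 288, 1972.

[SP] *The Stacks Project*.

[Suz] T. Suzuki, *Grothendieck's pairing on Néron component groups: Galois descent from the semistable case*, Kyoto J. Math. 60 (2020), arXiv:1410.3046.

[Zin] T. Zink, *Cartiertheorie kommutativer formaler Gruppen*, Teubner, 1984.
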